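\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rank}{\operatorname{rank}}

\begin{document}
\title{Growth factor of large random matrices under complete pivoting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the exponent of the average-case growth factor $\rho$ of Gaussian elimination with complete pivoting. For an $n\times n$ matrix with independent and identically distributed subgaussian entries, possibly discrete and with any mean, we prove that
\[
c\sqrt{n/\log n}\le \rho\le \sqrt n\,\exp\big(C(\log\log n)^2\big)
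\]
with probability at least $1-n^{-\alpha}$, for every fixed $\alpha>0$. This confirms the exponent $1/2$ observed by Trefethen and Schreiber in 1990. For Gaussian entries the upper bound is optimal at this level of confidence, up to the value of $C$. We also show that the $k$th pivot is asymptotic to $\sqrt k$ in geometric mean over windows of polylogarithmic length. The proof applies Girko's method of perpendiculars to the regularized log determinant of the submatrices selected by the algorithm.
\end{abstract}
\keywords{Gaussian elimination, complete pivoting, growth factor, logarithmic determinant, method of perpendiculars, local law}
\subjclass{Primary 60B20; Secondary 65F05, 15A23}
\maketitle

\section{Introduction}

The rounding errors of Gaussian elimination are controlled by the growth factor, the ratio of the largest entry created during the elimination to the largest entry of the input. Wilkinson \cite{W} showed in 1961 that it is at most $n^{O(\log n)}$ under complete pivoting, while it can equal $2^{n-1}$ under partial pivoting. The bound for complete pivoting was long thought to be very pessimistic, and the value $n$ was conjectured in its place. Gould \cite{Go} found a counterexample to that conjecture; see also Edelman and Urschel \cite{EU}. Bisain, Edelman and Urschel \cite{BEU} improved the constant in Wilkinson's exponent. Recently, Shah and Urschel \cite{SU} proved that the worst case really is quasi-polynomial. A polynomial bound for complete pivoting must therefore exploit some property of the input.

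The study of random inputs goes back to Trefethen and Schreiber \cite{TS}. For several entry distributions and $n\le1024$, they found that the average growth, normalized by the standard deviation of the entries, is close to $n^{2/3}$ for partial pivoting and approximately $n^{1/2}$ for complete pivoting. For partial pivoting on Gaussian matrices there is now a rigorous theory. Sankar \cite{S} proved the bound $n^{O(\log n)}$, and Huang and Tikhomirov \cite{HT} proved a polynomial bound. Urschel \cite{U} settled a conjecture of Trefethen by showing that, for every $\alpha>0$, the growth factor is at most
\begin{equation}\label{eq:urschel}
\sqrt n\,\exp\big(C_\alpha\sqrt{\log n}\big)
\end{equation}
with probability $1-n^{-\alpha}$. Spielman and Yu \cite{SY} gave quasi-polynomial lower bounds for the probability of large growth.

These upper bounds use the fact that the first $k$ partial pivots are independent of the last $n-k$ columns. Under complete pivoting every pivot depends on the whole matrix, and no such columns are left. As far as we know, the best bound available for complete pivoting on random matrices, even Gaussian ones, has been the worst-case bound $n^{O(\log n)}$.

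In this paper, we show that the growth factor under complete pivoting is $n^{1/2+o(1)}$ for every nondegenerate subgaussian entry distribution. The correction to $\sqrt n$ is smaller than the one in \eqref{eq:urschel}, and for Gaussian entries we show that it cannot be removed.

Our starting point is the treatment of log determinants by Heiny and Parolya \cite{HP}, which is based on Girko's method of perpendiculars \cite{Gi}. There a log determinant is written as a sum of logarithms of quadratic forms, each in one new row. The matrices of these forms are controlled by regularizing them and deleting a column. The scheme suits our problem because the product of the first $k$ pivots is a determinant. However, the new row and column are now chosen by the algorithm, so the increments are no longer martingale differences. We recover concentration of each increment by deleting one row and one column. We then keep the errors from accumulating by moving the regularization parameter along the characteristics of a Burgers equation. Characteristics are a known tool for local laws \cite{HL,vSW}, and the discrete shift of the spectral parameter resembles the barrier method of \cite{BSS}.

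The paper is organized as follows. Section~\ref{sec:main} describes the algorithm and states the results. Section~\ref{sec:local} proves a local law for the small singular values of the selected submatrices, which may be useful for other adaptive algorithms. The main results are proved in Section~\ref{sec:proofs}. The appendices contain two auxiliary lemmas and the results quoted from the literature.

\section{Main results}\label{sec:main}

Let $A=(a_{ij})$ be a real $n\times n$ matrix and put $S_0=A$. In step $k$, complete pivoting selects an entry of $S_{k-1}$ of largest modulus. We denote its position, in the original labels, by $(i_k,j_k)$ and its modulus by $p_k$. With $I_k=\{i_1,\dots,i_k\}$ and $J_k=\{j_1,\dots,j_k\}$, the next Schur complement is
\[
S_k(i,j)=S_{k-1}(i,j)-\frac{S_{k-1}(i,j_k)\,S_{k-1}(i_k,j)}{S_{k-1}(i_k,j_k)}\,,\qquad i\notin I_k,\ j\notin J_k\,.
\]
The algorithm stops after $\rank A$ steps, and we set $p_k=0$ afterwards. Ties are broken by taking the first maximal entry in an ordering of the remaining positions. This ordering may depend on the earlier pivot positions, but on nothing else. The usual implementation with row and column swaps is of this kind. All computations are in exact arithmetic. The growth factor is
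\[
\rho(A)=\max_{k}p_k/p_1\,,\qquad \rho(0)=1\,.
\]

Let $g(r)$ be the supremum of $\rho$ over all real $r\times r$ matrices and all ways of breaking ties. The function $g$ is nondecreasing, and Wilkinson's bound \cite{W} gives
\begin{equation}\label{eq:wilk}
g(r)\le r^{1/2}\big(2\cdot3^{1/2}\cdots r^{1/(r-1)}\big)^{1/2}\le\exp(C\log^2r)\,,\qquad r\ge2\,.
\end{equation}

We work under the following assumption.
\begin{equation}\tag{A}\label{A}
\begin{gathered}
\text{The $a_{ij}$ are i.i.d.\ with a fixed law of variance one,}\\
\text{and }\E\exp(c\,a_{11}^2)<\infty\text{ for some }c>0.
\end{gathered}
\end{equation}
The mean $\mu=\E a_{11}$ is arbitrary. Up to scaling, \eqref{A} covers Gaussian, uniform, sign and Bernoulli matrices. The positive constants $c,C$, and those implied by $O(\cdot)$, depend only on the law of $a_{11}$ and may change from line to line. We always assume that $n$ is sufficiently large.

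\begin{theorem}\label{thm:main}
Assume \eqref{A}. For every $u\ge\log^2n$,
\begin{equation}\label{eq:tail}
\P\Big(\rho(A)>C\sqrt n\;g\big(\lceil Cu^2\rceil\big)\Big)\le Ce^{-u}\,.
\end{equation}
For every $\alpha>0$ there is $c_\alpha>0$ such that, for all large $n$,
\begin{equation}\label{eq:main}
\P\Big(c_\alpha\sqrt{n/\log n}\le\rho(A)\le\sqrt n\,e^{C(\log\log n)^2}\Big)\ge1-n^{-\alpha}\,.
\end{equation}
Moreover,
\begin{equation}\label{eq:mean}
(1-o(1))\sqrt n\le\E\max_kp_k\le\sqrt n\,e^{C(\log\log n)^2}\,.
\end{equation}
\end{theorem}

The expectation in \eqref{eq:mean} is the average growth in the normalization of \cite{TS}. Theorem~\ref{thm:main} is a consequence of the following description of the pivots, in which even the leading constant is identified.

\begin{theorem}\label{thm:profile}
Assume \eqref{A} and let $\log^2n\le u\le\sqrt n$. With probability at least $1-Ce^{-u}$, the matrix $A$ is invertible and
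\begin{equation}\label{eq:profile}
\Big|\frac1w\sum_{j=k+1}^{k+w}\log\frac{p_j}{\sqrt j}\Big|\le C\Big(\frac{u^2}{w}\Big)^{1/3}
\end{equation}
for all integers $k,w$ with $Cu^2\le w\le k$ and $k+w\le n$.
\end{theorem}

The worst-case function $g$ in \eqref{eq:tail} is not an artifact of the proof.

\begin{theorem}\label{thm:lower}
Let the $a_{ij}$ be independent standard normal variables. For $2\le r<n$,
\[
\P\Big(\rho(A)\ge\frac{c\sqrt n\;g(r)}{r^2(\log n)^{3/2}}\Big)\ge\exp\Big(-Cr^2\big(r+(\log\log n)^2\big)\Big)\,.
\]
\end{theorem}

The theorem of Shah and Urschel \cite{SU} states that
\begin{equation}\label{eq:SU}
g(r)\ge\exp(c\log^2r)\qquad\text{for all large }r\,.
\end{equation}
We use \eqref{eq:SU} only in the next statement.

\begin{corollary}\label{cor}
Let the $a_{ij}$ be independent standard normal variables. For $C(\log\log n)^2\le h\le c\log^2n$,
\[
\exp\big(-e^{C\sqrt h}\big)\le\P\big(\rho(A)>\sqrt n\,e^h\big)\le\exp\big(-e^{c\sqrt h}\big)\,.
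\]
The lower bound holds on the larger range $\log\log n\le h\le c\log^2 n$. In particular, for every $\alpha>0$ the $(1-n^{-\alpha})$-quantile of $\rho(A)$ is $\sqrt n\exp\big(\Theta((\log\log n)^2)\big)$.
\end{corollary}

Thus the upper bound in \eqref{eq:main} is optimal, up to $C$, among bounds that hold with probability $1-n^{-\alpha}$. We do not determine the median of $\rho(A)$ beyond the bounds in \eqref{eq:main}. Theorem~\ref{thm:profile} suggests that it has order $\sqrt{n/\log n}$ in the Gaussian case, but we have no proof of this.

\section{Pivot blocks: Local law}\label{sec:local}

We write $|\cdot|$ for the Euclidean norm, and $\|\cdot\|$ and $\|\cdot\|_F$ for the operator and Frobenius norms. For $0\le k\le\rank A$, the \emph{pivot block} is $B_k=(a_{i_lj_{l'}})_{l,l'\le k}$. It satisfies $|\det B_k|=p_1\cdots p_k$. Let $\sigma_1,\dots,\sigma_k$ be its singular values. For $t>0$ we put
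\begin{align*}
f_k(t)&=\tfrac12\log\det(B_kB_k^\top+t^2I)\,,&m_k(t)&=f_k'(t)=\sum_{l=1}^k\frac{t}{\sigma_l^2+t^2}\,,\\
z_k(t)&=t+m_k(t)\,,&y_k(t)&=t\,z_k(t)\,,
\end{align*}
with $f_0=m_0=0$. In this section we find $z_k(t)$ down to $t$ of order $(\log n)/\sqrt k$. We begin with three deterministic lemmas.

\begin{lemma}\label{lem:basic}
The function $y_k$ is continuous and increasing, $y_k(t)\ge t^2$, and $z_k(t)/t$ is nonincreasing. Furthermore,
\[
|z_k'(t)|\le\frac{z_k(t)}t\,,\qquad|z_k''(t)|\le\frac{6z_k(t)}{t^2}\,,\qquad|y_{k+1}(t)-y_k(t)|\le3\,,
\]
the last inequality for $k<\rank A$.
\end{lemma}

\begin{proof}
All claims but the last follow term by term. For the last, extend $B_k$ by a zero row and a zero column. This adds one to $\sum_lt^2/(\sigma_l^2+t^2)$. The resulting matrix differs from $B_{k+1}$ by a matrix of rank at most two, so the counting functions of their singular values differ by at most two. Since $\sigma\mapsto t^2/(\sigma^2+t^2)$ is monotone with values in $[0,1]$, the claim follows.
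\end{proof}

The next lemma is a two-sided, regularized form of the base-times-height formula.

\begin{lemma}\label{lem:perp}
Write $B_{k+1}=\begin{pmatrix}B_k&\tilde x\\x^\top&d\end{pmatrix}$ and put
\[
N=\begin{pmatrix}0&B_k\\-B_k^\top&0\end{pmatrix},\qquad G=(tI+N)^{-1},\qquad U=\begin{pmatrix}0&\tilde x\\-x&0\end{pmatrix}\in\R^{2k\times2}\,.
\]
Then
\begin{equation}\label{eq:perp}
f_{k+1}(t)-f_k(t)=\tfrac12\log\det T(t)\,,\qquad T(t)=\begin{pmatrix}t&d\\-d&t\end{pmatrix}+U^\top GU\,.
\end{equation}
Both diagonal $k\times k$ blocks of $G$ have trace $m_k(t)$, and both diagonal blocks of $G^2$ have trace $-m_k'(t)$. If $\Gamma$ is $G$, $tG^2$ or the transpose of one of these, then $\Gamma$ commutes with $N$ and
\begin{equation}\label{eq:norms}
\|\Gamma\|\le1/t\,,\qquad\|\Gamma\|_F^2\le2m_k(t)/t\,,\qquad\|\Gamma N\|\le1\,.
\end{equation}
\end{lemma}

\begin{proof}
We have $\det(tI+N)=e^{2f_k(t)}$. After a simultaneous permutation of rows and columns, the analogous matrix for $B_{k+1}$ has upper left block $tI+N$ and off-diagonal blocks $U$ and $-U^\top$. The Schur complement of $tI+N$ in it is $T(t)$, which gives \eqref{eq:perp}.

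The diagonal blocks of $G=(tI-N)(t^2I-N^2)^{-1}$ are $t(B_kB_k^\top+t^2I)^{-1}$ and $t(B_k^\top B_k+t^2I)^{-1}$. Together with $G'=-G^2$, this gives the traces. Finally, $N$ is antisymmetric with eigenvalues $\pm\mathrm i\sigma_l$. Each $\Gamma$ is a function of $N$ whose corresponding eigenvalues have modulus at most $(\sigma_l^2+t^2)^{-1/2}$. This proves \eqref{eq:norms}.
\end{proof}

\begin{lemma}\label{lem:leave}
Let $A^{(ij)}$ be obtained from $A$ by replacing row $i$ and column $j$ by zeros. If $k\le\rank A$, $i\notin I_k$ and $j\notin J_k$, then the first $k$ pivot positions of $A^{(ij)}$ are those of $A$.
\end{lemma}

\begin{proof}
Suppose the first $l-1$ positions agree, where $l\le k$. The Schur complement of $A^{(ij)}$ at that stage is $S_{l-1}$ with row $i$ and column $j$ replaced by zeros. Since $p_l>0$, its maximal entries form a subset of those of $S_{l-1}$, and this subset contains $(i_l,j_l)$. The ordering used to break ties is the same for both matrices. Hence $(i_l,j_l)$ is selected again.
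\end{proof}

The new row and column in Lemma~\ref{lem:perp} are therefore among $n^2$ candidates, each of which is independent of the block that it borders. This leads to the following estimate of the increments.

\begin{proposition}\label{prop:incr}
Assume \eqref{A} and let $\log n\le u\le\sqrt n$. With probability at least $1-Ce^{-u}$, the following holds for all $0\le k<\rank A$ and all $t\in[1/n,2n]$ with $y_k(t)\ge Cu$:
\begin{align}
f_{k+1}(t)-f_k(t)&=\log z_k(t)+O\Big(\sqrt{u/y_k(t)}\Big)\,,\label{eq:incf}\\
z_{k+1}(t)-z_k(t)&=\frac{z_k'(t)}{z_k(t)}+O\Big(t^{-1}\sqrt{u/y_k(t)}\Big)\,.\label{eq:incz}
\end{align}
\end{proposition}

\begin{proof}
Let $\mathcal E_0$ be the event that, for every $k$, all $k\times k$ submatrices of $A-\mu\one\one^\top$ have norm at most $C\sqrt{ku}$. By Lemma~\ref{lem:conc}(b) with $s=4ku$ and a union bound over at most $n^{2k}$ submatrices, $\P(\mathcal E_0)\ge1-Ce^{-u}$. On $\mathcal E_0$ we have $\max|a_{ij}|\le C\sqrt u$.

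In the notation of Lemma~\ref{lem:perp}, for $\Gamma\in\{G,tG^2\}$ we define
\[
D_\Gamma(t)=U^\top\Gamma U-\tfrac12(\tr\Gamma)I_2\,,\qquad\Delta(t)=\sqrt{u\,z_k(t)/t}+u/t\,.
\]
The function $\Delta$ is decreasing and $\Delta\ge\sqrt u$. We claim that, with the stated probability,
\begin{equation}\label{eq:D}
\|D_\Gamma(t)\|\le C\Delta(t)\qquad\text{for all }k<\rank A,\ t\in[1/n,2n]\,.
\end{equation}
For $k=0$ we have $D_\Gamma=0$, so let $k\ge1$.

Fix $i,j,k,t$ and condition on the entries outside row $i$ and column $j$. Run the algorithm on $A^{(ij)}$. If it performs at least $k$ steps, form $N,G$ from its $k$th pivot block. Form $U$ from the entries of row $i$ of $A$ in its pivot columns and the entries of column $j$ of $A$ in its pivot rows. These $2k$ entries are conditionally i.i.d.\ with the law of $a_{11}$.

Let $\bar U$ be the conditional mean of $U$ and put $U_0=U-\bar U$. Each entry of $U_0^\top\Gamma U_0$ is a quadratic form in $2k$ independent centered variables, given by one block of $\pm\Gamma$. By Lemma~\ref{lem:perp}, the conditional mean of this matrix is $\frac12(\tr\Gamma)I_2$. Lemma~\ref{lem:conc}(a) and \eqref{eq:norms} show that, with probability at least $1-Ce^{-10u}$,
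\begin{equation}\label{eq:D1}
\|D_\Gamma(t)\|\le C\Delta(t)+C\sqrt u\big(\|\Gamma\bar U\|+\|\Gamma^\top\bar U\|\big)+\|\bar U^\top\Gamma\bar U\|\,.
\end{equation}
We take a union bound over $i,j,k$ and over $t$ in the grid $n^{-5}\mathbb Z\cap[1/n,2n]$. There are at most $2n^9$ choices, so the total failure probability is at most $Ce^{-u}$. By Lemma~\ref{lem:leave} with $(i,j)=(i_{k+1},j_{k+1})$, inequality \eqref{eq:D1} then holds on the grid for the blocks of $A$ itself.

Next we bound the terms that involve the mean. Put $v=k^{-1}\one\in\R^k$ and $V=\begin{pmatrix}v&0\\0&v\end{pmatrix}$, so that $\|V\|\le1$ and $\|V\|^2=1/k$. On $\mathcal E_0$, both $B_kv$ and $B_k^\top v$ are within $C\sqrt u$ of $\mu\one$. Hence
\[
\bar U=NV+E\,,\qquad\|E\|\le C\sqrt u\,,\qquad\|N\|\le Ck\sqrt u\,.
\]
By \eqref{eq:norms}, $\|\Gamma\bar U\|$ and $\|\Gamma^\top\bar U\|$ are at most $1+C\sqrt u/t$, and
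\[
\|\bar U^\top\Gamma\bar U\|\le\|N\|/k+2\|E\|+\|E\|^2/t\le C(\sqrt u+u/t)\,.
\]
This proves \eqref{eq:D} on the grid. On $\mathcal E_0$ we have $\|U\|^2\le Cn^2$, and $\|\Gamma'(t)\|\le3/t^2$. So $D_\Gamma$ is $Cn^4$-Lipschitz on $[1/n,2n]$. Comparing $t$ with the next grid point on its right gives \eqref{eq:D} for all $t$.

Now write $z=z_k(t)$ and $\delta=\sqrt{u/y_k(t)}$. If $\delta\le1$, then $\Delta(t)\le2z\delta$. From \eqref{eq:D} and $|d|\le C\sqrt u$ we obtain
\[
T(t)=z\big(I_2+O(\delta)\big)\,,\qquad T'(t)=z_k'(t)I_2-t^{-1}D_{tG^2}(t)=z_k'(t)I_2+O(z\delta/t)\,.
\]
For small $\delta$, the first relation and \eqref{eq:perp} give \eqref{eq:incf}. Differentiating \eqref{eq:perp} yields $z_{k+1}-z_k=\frac12\tr(T^{-1}T')$. Together with $|z_k'|\le z/t$, this gives \eqref{eq:incz}.
\end{proof}

Relation \eqref{eq:incz} is a discrete Burgers equation. The solution of its continuous version with $z_0(t)=t$ is
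\[
\bar z_k(t)=\tfrac12\big(t+\sqrt{t^2+4k}\big)\,,
\]
which corresponds to the quarter-circle law. We put $\theta_k(t)=t\sqrt k+t^2$ and note that $\theta_k(t)/2\le t\bar z_k(t)\le\theta_k(t)$. The main result of this section reads as follows.

\begin{theorem}\label{thm:local}
Assume \eqref{A} and let $\log n\le u\le\sqrt n$. On the event of Proposition~\ref{prop:incr}, for all $k\le\rank A$ and $t\in[1/n,n]$ with $\theta_k(t)\ge Cu$,
\[
\big|\log\big(z_k(t)/\bar z_k(t)\big)\big|\le C\sqrt{u/\theta_k(t)}\,,\qquad\theta_k(t)/4\le y_k(t)\le2\theta_k(t)\,.
\]
\end{theorem}

\begin{proof}
The argument is deterministic. Let $C_0$ be a large constant. Suppose first that $y:=y_k(t)\ge C_0u$. We go backwards from $t_k=t$ by setting
\[
\zeta_j=z_j(t_j)\,,\qquad Y_j=t_j\zeta_j\,,\qquad t_{j-1}=t_j+1/\zeta_j\,.
\]
Assume that $Y_k,Y_{k-1},\dots,Y_j\ge C_0u$ for some $j\ge1$. For $j\le l\le k$ we have $\zeta_l^2\ge Y_l\ge1$, so $t_j\in[1/n,2n]$.

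Write $s=t_j$ and $z=z_{j-1}$. Lemma~\ref{lem:basic} gives $|z(s)-\zeta_j|\le3/s$. In particular, $\zeta_j/2\le z(s)\le2\zeta_j$ and $sz(s)\ge Y_j/2$. By \eqref{eq:incz},
\[
\zeta_j=z(s)+\frac{z'(s)}{z(s)}+O\big(\zeta_j\sqrt u\,Y_j^{-3/2}\big)\,.
\]
On $[s,\infty)$ we have $|z''|\le6z(s)/s^2$, so Taylor's formula gives
\[
\zeta_{j-1}=z(s+1/\zeta_j)=z(s)+\frac{z'(s)}{\zeta_j}+O\big(\zeta_jY_j^{-2}\big)\,.
\]
The two first-order terms nearly cancel:
\[
|z'(s)|\,\Big|\frac1{\zeta_j}-\frac1{z(s)}\Big|\le\frac{z(s)}s\cdot\frac{3}{s\,\zeta_jz(s)}=3\zeta_jY_j^{-2}\,.
\]
Consequently,
\begin{equation}\label{eq:char}
\frac{\zeta_{j-1}}{\zeta_j}=1+O\big(\sqrt u\,Y_j^{-3/2}\big)\,,\qquad Y_{j-1}=(Y_j+1)\frac{\zeta_{j-1}}{\zeta_j}=Y_j+1+O\Big(\sqrt{u/Y_j}\Big)\,.
\end{equation}
For large $C_0$ this implies $Y_{j-1}\ge Y_j+1/2$. By induction, \eqref{eq:char} holds for all $1\le j\le k$, and $Y_j\ge y+(k-j)/2$.

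The errors in the first relation are now summable, since $\sum_jY_j^{-3/2}\le5y^{-1/2}$. With $\delta=\sqrt{u/y}$ we obtain
\[
\zeta_0=z_k(t)\big(1+O(\delta)\big)\,,\qquad Y_0=y+k+O(k\delta)\,.
\]
Since $z_0(t_0)=t_0$, we have $Y_0=\zeta_0^2$. Therefore
\[
\psi(z_k(t))=1+O(\delta)\,,\qquad\text{where }\psi(\zeta)=\frac{\zeta^2}{t\zeta+k}\,.
\]
We have $\psi(\bar z_k(t))=1$, and the derivative of $\log\psi$ with respect to $\log\zeta$ is at least one. For large $C_0$ it follows that
\begin{equation}\label{eq:impl}
\big|\log\big(z_k(t)/\bar z_k(t)\big)\big|\le C\delta\le\log2\,,\qquad\theta_k(t)/4\le y_k(t)\le2\theta_k(t)\,.
\end{equation}

It remains to show that $\theta_k(t)\ge5C_0u$ implies $y_k(t)\ge C_0u$. If not, Lemma~\ref{lem:basic} provides $t'\in(t,\sqrt{C_0u}\,]$ with $y_k(t')=C_0u$. Applying \eqref{eq:impl} at $t'$ gives $C_0u\ge\theta_k(t')/4\ge5C_0u/4$, a contradiction.
\end{proof}

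\section{Proofs of the main results}\label{sec:proofs}

\subsection{Preliminaries}
Let $j\le k\le\rank A$. Consider the submatrix of $S_{j-1}$ with rows $i_j,\dots,i_k$ and columns $j_j,\dots,j_k$. Complete pivoting can be run on it with pivots $p_j,\dots,p_k$. Hence
\begin{equation}\label{eq:window}
p_k\le g(k-j+1)\,p_j\,.
\end{equation}

Suppose that $A$ is invertible and $1\le k<n$. Permute its rows and columns so that $B_k$ is the upper left block, and partition $Z=A^{-1}$ accordingly. The block inversion formula gives
\begin{equation}\label{eq:block}
Z_{22}=S_k^{-1}\,,\qquad B_k^{-1}=Z_{11}-Z_{12}S_kZ_{21}\,.
\end{equation}

\subsection{Proof of Theorem~\ref{thm:profile}}
We work on the intersection of the event of Proposition~\ref{prop:incr} with the event
\begin{equation}\label{eq:good}
p_1\le C\sqrt u\,,\qquad A\text{ is invertible}\,,\qquad\|A^{-1}\|\le\sqrt n\,e^u\,.
\end{equation}
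By \eqref{A} and Lemma~\ref{lem:LTV}, this intersection has probability at least $1-Ce^{-u}$. Given $k$ and $w$, we put
\[
\eta=(u^2/w)^{1/3}\,,\qquad\theta=u/\eta^2\,,\qquad t=\theta/\sqrt k\,.
\]
The condition $w\ge Cu^2$ makes $\eta$ smaller than any prescribed constant. Note that $\theta u=\eta w$, so $\theta\le\eta k$ and $t\in[1/n,\sqrt k]$. For $k\le j\le k+w$ we have $\theta\le\theta_j(t)\le3\theta$. Thus Theorem~\ref{thm:local} applies to all these $j$ and gives
\begin{equation}\label{eq:yj}
z_j(t)=\bar z_j(t)\big(1+O(\eta)\big)\,,\qquad\theta/4\le y_j(t)\le6\theta\,.
\end{equation}

Let $\Phi_j=f_j(t)-\log|\det B_j|$ be the error caused by the regularization. Then
\[
\sum_{j=k+1}^{k+w}\log p_j=\sum_{j=k}^{k+w-1}\big(f_{j+1}(t)-f_j(t)\big)+\Phi_k-\Phi_{k+w}\,.
\]
Therefore \eqref{eq:profile} follows from the two relations
\begin{align}
f_{j+1}(t)-f_j(t)&=\log\sqrt{j+1}+O(\eta)\,,&&k\le j<k+w\,,\label{eq:R1}\\
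0\le\Phi_j&\le C\eta w\,,&&k\le j\le k+w\,,\label{eq:R2}
\end{align}
which are proved in the next two subsections.

\subsection{Proof of \eqref{eq:R1}}
By \eqref{eq:incf} and \eqref{eq:yj}, the left-hand side equals $\log\bar z_j(t)+O(\eta)$. Since $\sqrt j\le\bar z_j(t)\le\sqrt j+t$, we have
\[
\bar z_j(t)/\sqrt{j+1}=1+O\big(t/\sqrt k+1/k\big)=1+O(\theta/k)=1+O(\eta)\,.
\]

\subsection{Proof of \eqref{eq:R2}}
A crude bound on $B_j^{-1}$ is enough. For $j<n$, relations \eqref{eq:wilk} and \eqref{eq:good} and the assumption $u\ge\log^2n$ give
\[
\|S_j\|\le n\,g(n)\,p_1\le e^{Cu}\,.
\]
By \eqref{eq:block}, $\|B_j^{-1}\|\le e^{Cu}$. For $j=n$ this bound is contained in \eqref{eq:good}.

For $x\ge0$ we have $\log(1+x)\le\frac x{1+x}\big(1+\log(1+x)\big)$, which is equivalent to $\log(1+x)\le x$. Summing over the singular values of $B_j$, we obtain
\[
0\le2\Phi_j=\sum_{l=1}^j\log\Big(1+\frac{t^2}{\sigma_l^2}\Big)\le t\,m_j(t)\Big(1+\log\big(1+t^2\|B_j^{-1}\|^2\big)\Big)\le C\theta u=C\eta w\,.
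\]
This completes the proof of Theorem~\ref{thm:profile}.\qed

\subsection{Proof of Theorem~\ref{thm:main}}
Let $w=\lceil Cu^2\rceil$ with the constant $C\ge1$ of Theorem~\ref{thm:profile}. If $2w>n$, then $\rho(A)\le g(2w)$ and there is nothing to prove. Otherwise $u\le\sqrt n$, and we work on the event of that theorem.

For $k\le2w$ we have $p_k\le g(2w)p_1$. For $k>2w$, we apply \eqref{eq:profile} to the window $k-w<j\le k$. It contains an index $j$ with $p_j\le C\sqrt n$, so \eqref{eq:window} gives $p_k\le C\sqrt n\,g(w)$. Finally, $p_1\ge c$ with probability at least $1-e^{-cn^2}$. This proves \eqref{eq:tail}.

Taking $u=\log^2n$ in \eqref{eq:tail} and using \eqref{eq:wilk}, we get the upper bound in \eqref{eq:main}. For the lower bound we use \eqref{eq:profile} with $u=\log^2n$, $w=\lceil\log^5n\rceil$ and $k=n-w$. It shows that $\max_jp_j\ge(1-o(1))\sqrt n$ with probability at least $1-Ce^{-\log^2n}$. This gives the lower bound in \eqref{eq:mean}. It also gives the lower bound in \eqref{eq:main}, because $p_1\le C_\alpha\sqrt{\log n}$ with probability at least $1-n^{-\alpha}/2$.

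For the upper bound in \eqref{eq:mean}, we apply \eqref{eq:tail} with $u=\log^3n$ and use $\rho(A)\le g(n)$ on the exceptional event. By the Cauchy--Schwarz inequality and $\E p_1^2\le C\log n$,
\[
\E\max_kp_k\le\big(\E p_1^2\big)^{1/2}\Big(\sqrt n\,e^{C(\log\log n)^2}+Cg(n)e^{-u/2}\Big)\le\sqrt n\,e^{C(\log\log n)^2}\,.
\]
The proof is complete.\qed

\subsection{Proof of Theorem~\ref{thm:lower}}
We show that the last $r\times r$ Schur complement has a reasonable chance of being close to a multiple of a worst-case matrix. Let $k=n-r$ and $S=S_k$. Let $\mathcal F$ be generated by the first $k$ pivot positions and by the entire rows $i_1,\dots,i_k$ of $A$.

Fix a sequence of $k$ pivot positions and the corresponding rows. The Schur complement entries of any other row are linear functions of that row. Up to a null set, the algorithm selects the given sequence exactly when the fixed rows satisfy a condition of their own and each of the other $r$ rows lies in a set $\mathcal K\subset\R^n$. This set is defined by requiring the Schur complement entries of the row before step $l$ to be smaller in modulus than $p_l$, for all $l\le k$. It is open, convex and symmetric, and it is the same for all $r$ rows. Given $\mathcal F$, these rows are thus independent Gaussian vectors conditioned on $\mathcal K$. The same description is used for partial pivoting in \cite{HT}.

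The rows of $S$ are the images of these rows under one $\mathcal F$-measurable linear map onto $\R^r$. By Pr\'ekopa's theorem that marginals of log-concave densities are log-concave \cite{P}, they are conditionally i.i.d.\ with an even log-concave density $\varphi$.

Put $a=c\sqrt n/(r\log n)$ and $b=\sqrt n\,e^{C(\log\log n)^2}$, and consider the event
\[
\mathcal G=\Big\{\|S^{-1}\|\le1/a\,,\ \ \max_{i,j}|S(i,j)|\le b\,,\ \ p_1\le3\sqrt{\log n}\Big\}\,.
\]
By \eqref{eq:block}, Lemma~\ref{lem:inverse} and Theorem~\ref{thm:main}, we have $\P(\mathcal G)\ge3/4$ for suitable $c,C$. Hence the event $\mathcal H=\{\P(\mathcal G\mid\mathcal F)\ge1/2\}$ has probability at least $1/2$. Since $p_1$ is $\mathcal F$-measurable, $p_1\le3\sqrt{\log n}$ almost surely on $\mathcal H$.

Condition on an outcome of $\mathcal F$ in $\mathcal H$, and put $\lambda=(4r)^{-1}(2b)^{-r}$. The probability that some row of $S$ lies in $[-b,b]^r\cap\{\varphi<\lambda\}$ is at most $1/4$. So there is a matrix $S^*$ with $\|(S^*)^{-1}\|\le1/a$ whose rows all lie in $\{\varphi\ge\lambda\}$. This level set is convex and symmetric. It therefore contains the image of the $\ell^1$ unit ball under $(S^*)^\top$, and hence the Euclidean ball of radius $a/\sqrt r$ about the origin.

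Take $M$ and $\varepsilon$ from Lemma~\ref{lem:robust}, and put $\tau=a/(2r)$. If $\max|E_{ij}|\le\varepsilon$, then the rows of $\tau(M+E)$ lie in that ball. Thus, on $\mathcal H$,
\[
\P\Big(\max_{i,j}|S(i,j)-\tau M_{ij}|\le\tau\varepsilon\,\Big|\,\mathcal F\Big)\ge\big(\lambda(2\tau\varepsilon)^r\big)^r=(4r)^{-r}\Big(\frac{\tau\varepsilon}b\Big)^{r^2}\,,
\]
where the rows and columns of $S$ are relabeled $1,\dots,r$. The right-hand side is at least $\exp(-Cr^2(r+(\log\log n)^2))$. On this event, Lemma~\ref{lem:robust} shows that one of the last $r$ pivots is at least $\tau g(r)/16$. Dividing by $p_1\le3\sqrt{\log n}$ finishes the proof.\qed

\subsection{Proof of Corollary~\ref{cor}}
For the upper bound, take $u=e^{c_1\sqrt h}$ in \eqref{eq:tail}. By \eqref{eq:wilk}, the threshold there is at most $\sqrt n\,e^h$ if $c_1$ is small. The condition $u\ge\log^2n$ holds for $h\ge4c_1^{-2}(\log\log n)^2$, and $Ce^{-u}\le e^{-\sqrt u}$.

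For the lower bound, let $h\ge\log\log n$ and $r=\lceil e^{C_1\sqrt h}\rceil$. If $C_1$ is large, \eqref{eq:SU} gives $g(r)\ge e^{5h}$. The threshold in Theorem~\ref{thm:lower} then exceeds $\sqrt n\,e^h$. We have $r\ge(\log\log n)^2$, and $r<n$ for $h\le c\log^2n$. So the probability is at least $\exp(-Cr^3)\ge\exp(-e^{4C_1\sqrt h})$.

For $h=c(\log\log n)^2$ with small $c$, this lower bound is at least $\exp(-\sqrt{\log n})$, which exceeds $n^{-\alpha}$. Together with \eqref{eq:main}, this gives the statement about quantiles.\qed

\appendix

\section{Two auxiliary lemmas}

The first lemma removes ties by a diagonal scaling, a device also used in \cite{EU}.

\begin{lemma}\label{lem:robust}
Let $r\ge2$ and $\varepsilon=8^{-r}/(32r)$. There is an $r\times r$ matrix $M$ with $\max|M_{ij}|\le1$ such that, whenever $\max|E_{ij}|\le\varepsilon$, complete pivoting on $M+E$ has a pivot of modulus at least $g(r)/16$.
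\end{lemma}

\begin{proof}
Choose a matrix $M_0$ for which complete pivoting can proceed along the diagonal, with pivots $q_1=1,q_2,\dots$ in modulus and $q_l\ge g(r)/2$ for some $l$. One step at most doubles the largest entry, so $q_j\ge2^{-r}$ for $j\le l$.

Put $\kappa=1-1/(2r)$ and $M=DM_0D$, where $D=\operatorname{diag}(1,\kappa,\dots,\kappa^{r-1})$. The Schur complements along the diagonal are scaled in the same way. Before step $j\le l$, the corner entry of the Schur complement of $M$ therefore has modulus $\kappa^{2j-2}q_j\ge q_j/4$. All other entries are at most $\kappa$ times as large. The gap is thus at least $2^{-r}/(8r)$.

Suppose that, before step $j$, the Schur complements of $M$ and $M+E$ differ entrywise by at most $4^{j-1}\varepsilon$. This is less than half the gap. So the corner entry is strictly the largest in modulus for every matrix $W$ on the segment between them, and the algorithm selects it. On this segment, the four partial derivatives of $W_{xy}-W_{xj}W_{jy}/W_{jj}$ are at most one in modulus. After step $j$ the difference is therefore at most $4^j\varepsilon$. By induction, the $l$th pivot of $M+E$ is at least $q_l/4-4^r\varepsilon\ge g(r)/16$.
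\end{proof}

\begin{lemma}\label{lem:inverse}
If $A$ has independent standard normal entries, then with probability at least $9/10$ all entries of $Z=A^{-1}$ are at most $C(\log n)/\sqrt n$ in modulus.
\end{lemma}

\begin{proof}
Let $\gamma$ be an independent standard normal vector. By rotational invariance, $|Z\gamma|$ has the law of $|\gamma|\,|Ze_1|$. Here $1/|Ze_1|$ is the distance from the first row of $A$ to the span of the other rows, which is the modulus of a standard normal variable. Hence $\P(|Z\gamma|>s\sqrt n)\le1/s$. The Paley--Zygmund inequality gives $\P(|Z\gamma|\ge\|Z\|_F/2\mid Z)\ge3/16$. It follows that $\|Z\|_F\le C\sqrt n$ with probability at least $19/20$.

The matrix $Z$ has the law of $O_1ZO_2$, where $O_1,O_2$ are independent Haar orthogonal matrices. For a uniform unit vector $v$ and a fixed vector $x$,
\[
\P\big(|v^\top x|>3|x|\sqrt{(\log n)/n}\big)\le2n^{-9/2}\,.
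\]
We apply this first to the columns of $O_2$ and the rows of $Z$, and then to the rows of $O_1$ and the columns of $ZO_2$. With probability $1-o(1)$, all entries of $O_1ZO_2$ are then at most $9\|Z\|_F(\log n)/n$ in modulus.
\end{proof}

\section{Results from the literature}

\begin{lemma}[{\cite{RV} and \cite[Theorem 4.4.5]{V}}]\label{lem:conc}
Let the vector $\xi$ and the $k\times k$ matrix $\Xi$ have i.i.d.\ entries distributed as $a_{11}-\mu$, where \eqref{A} holds. Let $s\ge1$.
\begin{enumerate}
\item[(a)] For every real matrix $\Gamma$ and vector $x$, with probability at least $1-4e^{-s}$,
\[
|\xi^\top\Gamma\xi-\tr\Gamma|\le C\big(\sqrt s\,\|\Gamma\|_F+s\|\Gamma\|\big)\,,\qquad|x^\top\xi|\le C\sqrt s\,|x|\,.
\]
\item[(b)] With probability at least $1-2e^{-s}$, we have $\|\Xi\|\le C(\sqrt k+\sqrt s)$.
\end{enumerate}
\end{lemma}

\begin{lemma}[{\cite[Theorem 1.1]{LTV}}]\label{lem:LTV}
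Let $A$ be an $n\times n$ matrix with independent entries such that $\E\|A\|_F^2\le Kn^2$ and $\sup_x\P(|a_{ij}-x|\le1)\le\beta<1$ for all $i,j$. Then its smallest singular value satisfies
\[
\P\big(\sigma_{\min}(A)\le\varepsilon/\sqrt n\big)\le C\varepsilon+2e^{-cn}\,,\qquad\varepsilon\ge0\,,
\]
where $c,C$ depend only on $K$ and $\beta$.
\end{lemma}

Under \eqref{A}, a fixed multiple of $A$ satisfies these hypotheses, so the conclusion holds for $A$ with other constants.

{\small
\begin{thebibliography}{99}
\bibitem{BSS} J.~Batson, D.~A. Spielman and N.~Srivastava. Twice-Ramanujan sparsifiers. \emph{SIAM J. Comput.} 41 (2012), 1704--1721.
\bibitem{BEU} A.~Bisain, A.~Edelman and J.~Urschel. A new upper bound for the growth factor in Gaussian elimination with complete pivoting. \emph{Bull. Lond. Math. Soc.} 57 (2025); arXiv:2312.00994.
\bibitem{EU} A.~Edelman and J.~Urschel. Some new results on the maximum growth factor in Gaussian elimination. \emph{SIAM J. Matrix Anal. Appl.} 45 (2024), 967--991.
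\bibitem{Gi} V.~L. Girko. A refinement of the central limit theorem for random determinants. \emph{Theory Probab. Appl.} 42 (1998), 121--129.
\bibitem{Go} N.~Gould. On growth in Gaussian elimination with complete pivoting. \emph{SIAM J. Matrix Anal. Appl.} 12 (1991), 354--361.
\bibitem{HP} J.~Heiny and N.~Parolya. Log determinant of large correlation matrices under infinite fourth moment. arXiv:2112.15388 (2021).
\bibitem{HT} H.~Huang and K.~Tikhomirov. Average-case analysis of the Gaussian elimination with partial pivoting. \emph{Probab. Theory Related Fields} 189 (2024), 501--567.
\bibitem{HL} J.~Huang and B.~Landon. Rigidity and a mesoscopic central limit theorem for Dyson Brownian motion for general $\beta$ and potentials. \emph{Probab. Theory Related Fields} 175 (2019), 209--253.
\bibitem{LTV} G.~V. Livshyts, K.~Tikhomirov and R.~Vershynin. The smallest singular value of inhomogeneous square random matrices. \emph{Ann. Probab.} 49 (2021), 1286--1309.
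\bibitem{P} A.~Pr\'ekopa. On logarithmic concave measures and functions. \emph{Acta Sci. Math. (Szeged)} 34 (1973), 335--343.
\bibitem{RV} M.~Rudelson and R.~Vershynin. Hanson--Wright inequality and sub-gaussian concentration. \emph{Electron. Commun. Probab.} 18 (2013), no.~82.
\bibitem{S} A.~Sankar. \emph{Smoothed analysis of Gaussian elimination}. Ph.D. thesis, MIT, 2004.
\bibitem{SU} R.~Shah and J.~Urschel. Entry growth in Gaussian elimination. arXiv:2608.19189 (2026).
\bibitem{vSW} P.~von Soosten and S.~Warzel. Random characteristics for Wigner matrices. \emph{Electron. Commun. Probab.} 24 (2019), no.~75.
\bibitem{SY} D.~A. Spielman and X.~Yu. Large growth happens: Gaussian elimination with partial pivoting on random matrices. arXiv:2610.08701 (2026).
\bibitem{TS} L.~N. Trefethen and R.~S. Schreiber. Average-case stability of Gaussian elimination. \emph{SIAM J. Matrix Anal. Appl.} 11 (1990), 335--360.
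\bibitem{U} J.~Urschel. On the growth factor of random matrices. arXiv:2610.06785 (2026).
\bibitem{V} R.~Vershynin. \emph{High-Dimensional Probability}. Cambridge University Press, 2018.
\bibitem{W} J.~H. Wilkinson. Error analysis of direct methods of matrix inversion. \emph{J. ACM} 8 (1961), 281--330.
\end{thebibliography}}

\end{document}
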